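# The Galois group of a general sparse polynomial system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Galois group of the general system of $n$ Laurent polynomial equations in $n$ variables over $\mathbb C$, for arbitrary supports. The answer is an explicit permutation group built from the lattice geometry of the supports. The problem was previously open even for two trinomials in two variables.

## 1. Introduction

Let $A=(A_1,\dots,A_n)$ be finite subsets of $M=\mathbb Z^n$ with positive mixed volume. Let $\mathbb C^A$ be the space of systems
$$f_i(\xi)=\sum_{a\in A_i}c_{i,a}\xi^a=0,\qquad i\in[n]=\{1,\dots,n\}.$$
Let $G_A$ be the Galois group, over $\mathbb C(c_{i,a})$, of the roots in $(\mathbb C^*)^n$. It equals their monodromy group [H].

We shift the supports so that $0\in A_i$. For $I\subset[n]$, let $L_I$ be the lattice generated by $\bigcup_{i\in I}A_i$, and put $L=L_{[n]}$. Following the terminology of [E], call $A$ *reduced* if $L=M$, and *irreducible* if $\operatorname{rk}L_I>|I|$ for all nonempty proper $I$.

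### Previous results

- Esterov and Gusev [EG] proved that a reduced system with $A_1=\dots=A_n$ is solvable by radicals if and only if it has at most four roots. They conjectured the same for all reduced irreducible tuples.
- Esterov [E] proved the conjecture by showing that $G_A$ is symmetric for such tuples. This decides solvability for every $A$. He posed the problem of computing $G_A$ in general.
- For irreducible $A$, the group $G_A$ lies in a wreath product $K\wr S_d$ with $K\cong M/L$. Equality holds for $n=1$ (Dvornicich and Zannier; see [EL2]). Esterov and Lang [EL1] showed that it can fail for $n=2$. They gave sufficient conditions for equality and a complete criterion for equal supports. They left open the criterion in general, the group when equality fails (even for two trinomials), and the reducible case. See also [SY, §4.2].
- Esterov and Lang [EL2] computed $G_A$ for reducible tuples with $n=2$. They note that the general problem remains open even for $n=2$, and suggest that the product of the roots is the structure to examine in the irreducible case.

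### What is new

**Theorem 1 below computes $G_A$ for every $A$ and every $n$.** This settles Esterov's problem and the three questions left open in [EL1].

For irreducible $A$ the answer is
$$G_A=\{(k_1,\dots,k_d;\sigma)\in K\wr S_d:\ k_1+\dots+k_d\in H\},$$
where $H\subset K$ is generated by explicit weighted sums of facet normals. For arbitrary $A$ we obtain the order of $G_A$ and all its nonabelian composition factors, with multiplicities. This refines the multivariate Abel–Ruffini theorem.

The proof uses Harris's method of double transitivity plus a transposition [H], applied to the logarithms of the roots. Tracking the winding numbers of the roots and of their product is an idea of [EL1, EL2]. The decomposition of a tuple into blocks is standard; see [E, P].

## 2. Statement of the results

For a lattice $\Lambda$, put $\Lambda^\vee=\operatorname{Hom}(\Lambda,\mathbb Z)$ and $T(\Lambda)=\operatorname{Hom}(\Lambda,\mathbb C^*)$. Write $\mathbf e(t)=e^{2\pi it}$. A *logarithm* always means a preimage under $\mathbf e$.

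A *log root* of $f$ is an element $u\in\operatorname{Hom}(M,\mathbb C)$ such that $\mathbf e(u)\in T(M)$ is a root. Over a Zariski open subset of $\mathbb C^A$ the log roots form a covering. Its monodromy group $\operatorname{Mon}(A)$ induces $G_A$ on the roots.

### 2.1. Facings

Call a tuple $B=(B_1,\dots,B_k)$ in a lattice $\Lambda$ of rank $k$ *basic* if it is reduced and irreducible. For $0\ne v\in\Lambda^\vee$, let $B_i^v$ be the subset of $B_i$ on which $v$ is minimal. For a family of sets $F=(F_i)_{i\in J}$, let $L(F)$ be the lattice generated by the sets $F_i-F_i$.

A *facing* of $B$ (compare [EG]) is a family $F=(B_i^v)_{i\in J}$ in which $J$ is minimal subject to $\operatorname{rk}L(F)<|J|$. Then $\operatorname{rk}L(F)=|J|-1$.

For $g\in\mathbb C^B$, write $g_i^F=\sum_{b\in F_i}g_{i,b}z^b$. Consider the systems $g$ for which the $g_i^F$, $i\in J$, have a common zero in $T(\Lambda)$. Their closure is a hypersurface. Its irreducible equation $P_F$, the *eliminant*, has positive degree in each $g_i$ with $i\in J$ [St, §1].

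Put $\overline{L(F)}=\Lambda\cap\mathbb QL(F)$ and
$$v_F=[\overline{L(F)}:L(F)]\ \sum_v \operatorname{MV}(B_i^v:i\notin J)\,v\ \in\Lambda^\vee. \tag{1}$$
The sum is over primitive $v$ with $B_i^v=F_i$ for all $i\in J$. The mixed volume is taken in $(\Lambda\cap v^\perp)/\overline{L(F)}$, after translating the sets, and the empty mixed volume is $1$. Only facet normals of $\operatorname{conv}\sum B_i$ contribute.

### 2.2. Blocks

Positivity of the mixed volume means that $\operatorname{rk}L_I\ge|I|$ for all $I$. Call $I$ *tight* if equality holds. For tight $I$ and $J$,
$$|I\cap J|\le\operatorname{rk}L_{I\cap J}\le\dim(\mathbb QL_I\cap\mathbb QL_J)=|I|+|J|-\operatorname{rk}L_{I\cup J}\le|I\cap J|.$$
Hence $I\cap J$ and $I\cup J$ are tight, and $\mathbb QL_I\cap\mathbb QL_J=\mathbb QL_{I\cap J}$. So every subgroup $R\subset M$ has a smallest tight set $I(R)$ with $R\subset\mathbb QL_{I(R)}$.

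Fix a maximal chain of tight sets $\emptyset=I_0\subsetneq\dots\subsetneq I_s=[n]$. The sets $\beta_\ell=I_\ell\setminus I_{\ell-1}$ are the *blocks*. Every tight $I$ is a union of blocks, because $(I\cap I_\ell)\cup I_{\ell-1}$ is tight.

Put $R_\ell=L_{\beta_\ell}\cap\mathbb QL_{I_{\ell-1}}$ and choose a splitting
$$L_{\beta_\ell}=R_\ell\oplus\Lambda_\ell,\qquad a=r(a)+b(a).$$
By maximality of the chain, $B^{(\ell)}=(b(A_i))_{i\in\beta_\ell}$ is basic in $\Lambda_\ell$. Let $d_\ell$ be its mixed volume. Comparing ranks gives $\mathbb QL_I=\bigoplus_{\beta_\ell\subset I}\mathbb Q\Lambda_\ell$ for every tight $I$.

To each facing $F=(F_i)_{i\in J}$ of $B^{(\ell)}$ we attach two further data.

- Let $\widetilde F_i=\{a\in A_i:b(a)\in F_i\}$ for $i\in J$, and put $R_F=R_\ell\cap L(\widetilde F)$.
- Choose a monomial $\prod_p g_{i_p,b_p}$ of $P_F$, with repeated factors allowed. Choose $a_p\in A_{i_p}$ with $b(a_p)=b_p$, and put $\chi_F=\sum_p r(a_p)\in R_\ell$.

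A monomial of $P_F$ can be read off from a mixed subdivision of $F$ [St, §2]. Thus all these data are combinatorial.

### 2.3. The group

Let
$$X=\prod_{\ell=1}^s\bigl(\Lambda_\ell^\vee\times[d_\ell]\bigr).$$
For $x=(\nu_\ell,j_\ell)_\ell\in X$, let $\nu(x):\mathbb QM\to\mathbb Q$ be the linear function that restricts to $\nu_\ell$ on each $\Lambda_\ell$. For a subgroup $R\subset M$, write $x\sim_Rx'$ if

- $j_\ell=j'_\ell$ for all $\beta_\ell\subset I(R)$, and
- $\nu(x)-\nu(x')$ is integer-valued on $R+L_{I(R)}$.

This equivalence relation has finitely many classes. If $R\subset R_\ell$, it involves only the first $\ell-1$ components of $x$.

**Definition.** A map $\gamma:X\to X$ is *admissible* if, for every $\ell$, its $\ell$-th component has the form
$$(\gamma x)_\ell=\bigl(\nu_\ell+t_{\ell,j_\ell}(x),\ \sigma_\ell(x)(j_\ell)\bigr), \tag{2}$$
where the functions $\sigma_\ell:X\to S_{d_\ell}$ and $t_{\ell,j}:X\to\Lambda_\ell^\vee$ are constant on $\sim_{R_\ell}$-classes, and
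$$\sum_{j=1}^{d_\ell}t_{\ell,j}(x)=\sum_F\Bigl(\mu_F(x)+\lfloor\langle\nu(\gamma x),\chi_F\rangle\rfloor-\lfloor\langle\nu(x),\chi_F\rangle\rfloor\Bigr)v_F. \tag{3}$$
Here $F$ runs over the facings of $B^{(\ell)}$, and each $\mu_F:X\to\mathbb Z$ is some function constant on $\sim_{R_F}$-classes.

The floor terms involve only the first $\ell-1$ components of $\gamma$. So admissible maps are built one block at a time, with one linear condition at each step. Let $\Gamma$ be the set of admissible maps.

**Theorem 1.** *For every tuple $A$ of positive mixed volume, the log roots of a generic system can be labelled by $X$ so that $\operatorname{Mon}(A)=\Gamma$, and so that two labels give the same root exactly when they are $\sim_M$-equivalent. Consequently $G_A$ is the permutation group induced by $\Gamma$ on the finite set*
$$X/{\sim_M}\ =\ \Bigl(\bigl(\textstyle\bigoplus_\ell\Lambda_\ell^\vee\bigr)/M^\vee\Bigr)\times\prod_\ell[d_\ell].$$

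If $A$ is irreducible, then $s=1$, $R_1=0$ and $\Lambda_1=L$. The theorem then reads as follows.

**Corollary 2.** *Let $A$ be irreducible, and let $d$ be its mixed volume in $L$. Put $K=L^\vee/M^\vee$, and let $H\subset K$ be generated by the images of the vectors $v_F$. Then*
$$G_A=\{(k_1,\dots,k_d;\sigma)\in K\wr S_d:\ \textstyle\sum_jk_j\in H\}.$$
*In particular, $|G_A|=d!\,|K|^{d-1}|H|$, and $G_A=K\wr S_d$ if and only if $H=K$.*

Further consequences and examples are in §7.

## 3. Results used

We use the following standard fact.

**(T)** A nonempty Zariski open subset of a smooth connected complex variety is connected, and its inclusion is surjective on fundamental groups.

In particular, shrinking the base does not change a monodromy group.

Now let $B$ be basic in $\Lambda$, with mixed volume $d$.

**(P) The product of the roots** ([B, Theorem B]; [DS, Corollary 1.3], with the exponents computed in [DS, §3]). Suppose that $P_F(g)\neq0$ for all facings $F$. Then $g$ has exactly $d$ roots $z_1,\dots,z_d$ in $T(\Lambda)$, counted with multiplicity, and
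$$\prod_jz_j^{\,b}=\pm\prod_FP_F(g)^{\langle v_F,b\rangle}\qquad(b\in\Lambda).$$
The sign does not depend on $g$. We write it as $\mathbf e(\langle\epsilon,b\rangle)$ for a fixed $\epsilon\in\frac12\Lambda^\vee$.

**(D) The discriminant** ([E, Theorems 1.20, 3.13 and 3.21(4)]). Let $d\ge2$. The closure of the set of systems with a degenerate root in $T(\Lambda)$ has exactly one component of codimension one. A generic $g$ in this component has exactly one degenerate root $z$. This root has multiplicity two, and $\sum_i\lambda_i\,dg_i(z)=0$ with all $\lambda_i\ne0$.

We denote the irreducible equation of this component by $P_B$. The tuple $B$ is not itself a facing, so this notation is unambiguous.

## 4. Pairs of roots

**Lemma 3.** *Fix a subgroup $R\subset M$. Let $f\in\mathbb C^A$ be generic, and let $\xi,\xi'$ be roots that agree on $R$. Then the set $J=\{i:\xi=\xi'\text{ on }A_i\}$ is tight and contains $I(R)$.*

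*Proof.* Fix $J$. The pairs $(\xi,\xi')\in T(M)^2$ that agree on $R$ and give this $J$ form a set of dimension at most $2n-\operatorname{rk}(R+L_J)$.

Since $0\in A_i$, the equations $f_i(\xi)=f_i(\xi')=0$ impose one linear condition on $f_i$ if $i\in J$, and two independent conditions otherwise. So the triples $(f,\xi,\xi')$ form a set of dimension at most
$$\dim\mathbb C^A+|J|-\operatorname{rk}(R+L_J).$$
This set can dominate $\mathbb C^A$ only if $\operatorname{rk}(R+L_J)\le|J|$. In that case $J$ is tight and $R\subset\mathbb QL_J$. ∎

**Lemma 4.** *If $B$ is basic and $d\ge 2$, then $\operatorname{Mon}(B)$ is transitive on ordered pairs $(w,w')$ of log roots with $\mathbf e(w)\neq\mathbf e(w')$.*

*Proof.* Let $O\subset T(\Lambda)^2$ be the Zariski open set of pairs $(z,z')$ whose restrictions to each $B_i$ are different. The triples $(g,z,z')$ with $(z,z')\in O$ and $g(z)=g(z')=0$ form a vector bundle $Z$ over $O$.

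Apply Lemma 3, with $R=0$, to two distinct roots of a generic $g$. The set $J$ is proper because $B$ is reduced. It is therefore empty, because $B$ is irreducible. So over a small enough Zariski open set $U_B\subset\mathbb C^B$, the covering by ordered pairs of distinct roots is a nonempty Zariski open subset $Z'\subset Z$.

By (T), the space $Z'$ is connected and $\pi_1(Z')\to\pi_1(T(\Lambda)^2)$ is onto. Hence the pullback to $Z'$ of the universal covering of $T(\Lambda)^2$ is connected. This pullback is the covering of $U_B$ by the pairs $(w,w')$. ∎

Choose logarithms $w_1,\dots,w_d$ of the roots, and label $\nu+w_j$ by $(\nu,j)$. The permutations of the log roots that commute with translation by $\Lambda^\vee$ form the group $\Lambda^\vee\wr S_d$, acting by
$$(t_1,\dots,t_d;\sigma):(\nu,j)\mapsto(\nu+t_j,\sigma(j)).$$
The *sum* $(t;\sigma)\mapsto\sum_jt_j$ is a homomorphism. Let $W$ be its kernel.

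For $w,w'$ as in Lemma 4, the *reflection* $s_{w,w'}$ exchanges $w+\nu$ and $w'+\nu$ for all $\nu\in\Lambda^\vee$, and fixes the other log roots. The reflections lie in $W$, and they generate it. Indeed, the $s_{w_i,w_j}$ generate $S_d$, and $s_{w_i,w_j}s_{w_i+\nu,w_j}$ is the translation whose only nonzero entries are $t_j=\nu$ and $t_i=-\nu$.

## 5. Varying one block

Fix a block and drop the index $\ell$. For $y\in T(R)$, define the linear surjection
$$\operatorname{sp}_y:\mathbb C^{A_\beta}\to\mathbb C^B,\qquad f_i\mapsto\sum_{a\in A_i}c_{i,a}\,y^{r(a)}z^{b(a)}\quad(i\in\beta).$$
Let $F$ be a facing or, when $d\ge2$, the tuple $B$ itself. In the latter case $\widetilde F=A_\beta$ and $R_F=R$. The polynomial $P_{F,y}=P_F\circ\operatorname{sp}_y$ is irreducible, since it is the pullback of an irreducible polynomial under a linear surjection.

**Lemma 5.**

1. *If $P_{F,y}$ and $P_{F',y'}$ are proportional, then $F=F'$ and $y=y'$ on $R_F$.*
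2. *For a facing $F$, the polynomial $y^{-\chi_F}P_{F,y}$ depends only on $y|_{R_F}$.*

*Proof.* (1) We first show that at a generic point $g$ of $\{P_F=0\}$,
$$dP_F(g)(h)=\sum_{i\in J}\lambda_ih_i^F(z)\qquad(h\in\mathbb C^B) \tag{4}$$
for some $z\in T(\Lambda)$ and some nonzero numbers $\lambda_i$.

Suppose that $F$ is a facing, and let $z$ be a common zero of the $g_i^F$. The linear space $\{h:h_i^F(z)=0\text{ for }i\in J\}$ contains $g$ and lies in $\{P_F=0\}$. This gives (4) for some $\lambda_i$. Each $\lambda_i$ is nonzero, because $P_F$ depends on $g_i$ and cannot divide a nonzero partial derivative of itself.

Suppose that $F=B$. By (D), the variety of triples $(g,z,\lambda)$ with $g(z)=0$, $\sum\lambda_i\,dg_i(z)=0$ and all $\lambda_i\neq0$ dominates $\{P_B=0\}$. By generic smoothness, a generic $g$ lifts to such a triple at which every tangent vector $h$ to the hypersurface also lifts. Thus $h_i(z)+dg_i(z)\dot z=0$ for all $i$ and some $\dot z$. Multiplying by $\lambda_i$ and summing gives $\sum\lambda_ih_i(z)=0$. After rescaling $\lambda$, this is (4).

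By (4), at a generic zero of $P_{F,y}$ we have
$$\partial P_{F,y}/\partial c_{i,a}=\lambda_i\,y^{r(a)}z^{b(a)}\neq0\qquad(i\in J,\ a\in\widetilde F_i),$$
and all other partial derivatives vanish.

Now let $P_{F,y}$ and $P_{F',y'}$ be proportional, and compare their gradients at a generic common zero. The positions of the nonzero entries give $F=F'$. The entries themselves show that the character $(y/y',z/z')$ of $R\oplus\Lambda$ is constant on each $\widetilde F_i$. It is therefore trivial on $L(\widetilde F)$, and so $y=y'$ on $R\cap L(\widetilde F)=R_F$.

(2) The hypersurface $\{P_F=0\}$ is invariant under rescaling each $g_i$ and under translations of $T(\Lambda)$. Hence all monomials $\prod_pg_{i_p,b_p}$ of $P_F$ have the same degree in each $g_i$ and the same value of $\sum_pb_p$.

Every exponent of $y$ in $P_{F,y}$ has the form $\sum_pr(a'_p)$, for lifts $a'_p$ of the factors of such a monomial. Let $a_p$ be the lifts that define $\chi_F$. Equality of the degrees gives $\sum a'_p-\sum a_p\in L(\widetilde F)$. The $\Lambda$-component of this vector is zero. So it equals $\sum r(a'_p)-\chi_F$ and lies in $R_F$. ∎

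From now on, sums over $F$ run over facings only.

**Proposition 6.** *Let $Y\subset T(R)$ be finite. Let $V\subset\mathbb C^{A_\beta}$ be a nonempty Zariski open set such that, for all $f\in V$ and $y\in Y$, the system $\operatorname{sp}_yf$ has $d$ simple roots and no facing eliminant vanishes at it. Let*
$$\mathcal H\subset(\Lambda^\vee\wr S_d)^Y$$
*be the joint monodromy group, over $V$, of the log roots of these systems. Then $\mathcal H$ consists of all families $(t(y);\sigma(y))_{y\in Y}$ such that*
$$\sum_jt_j(y)=\sum_F\mu_F(y)\,v_F \tag{5}$$
*for some functions $\mu_F:Y\to\mathbb Z$, where $\mu_F(y)$ depends only on $y|_{R_F}$.*

*Proof.* By (P), the monodromy of a loop satisfies (5), with $\mu_F(y)$ the winding number of $P_{F,y}$ along the loop.

By Lemma 5, the proportionality classes of the irreducible polynomials $P_{F,y}$ are indexed exactly by the pairs $(F,y|_{R_F})$. So $\mu_F(y)$ depends only on $y|_{R_F}$. A meridian around a generic point of one of these hypersurfaces has winding number $1$ for that class and $0$ for all the others. Hence every choice of the functions $\mu_F$ occurs.

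It remains to prove that $W^Y\subset\mathcal H$. We may assume $d\ge2$. Fix $y\in Y$, and let $f^*$ be a generic zero of $P_{B,y}$.

By Lemma 5, no facing eliminant vanishes at any $\operatorname{sp}_{y'}f^*$, and $P_{B,y'}(f^*)\ne0$ for $y'\ne y$. The point $f^*$ also avoids the preimages of any discriminant components of codimension at least two. By (P) and (D), the systems $\operatorname{sp}_{y'}f^*$ with $y'\ne y$ have $d$ simple roots, while $\operatorname{sp}_yf^*$ has one double root and $d-2$ simple roots.

Consider a small meridian in $V$ around $f^*$. It fixes the logarithms of all roots that stay near the simple roots.

It exchanges the two roots near the double root. To see this, note that the incidence variety $\{(f,z):(\operatorname{sp}_yf)(z)=0\}$ is smooth, being a vector bundle over $T(\Lambda)$. Near the double root it is a two-sheeted branched covering of a neighbourhood of $f^*$. By smoothness, it remains connected after removing the preimage of $\{P_{B,y}=0\}$. The meridian generates the local fundamental group of the complement of this hypersurface, so it exchanges the two sheets.

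The two roots stay in a small ball. So the meridian acts as a reflection in the factor $y$, and as the identity in all other factors.

The projection of $\mathcal H$ to the factor $y$ is all of $\operatorname{Mon}(B)$. This follows from (T), because $V$ is Zariski open in $\operatorname{sp}_y^{-1}(\operatorname{sp}_yV)$, which is the product of the open set $\operatorname{sp}_yV$ and a vector space. By Lemma 4, conjugating our element within $\mathcal H$ gives every reflection in the factor $y$. These generate the copy of $W$ in that factor. ∎

## 6. Proof of Theorem 1

Write $u\in\operatorname{Hom}(M,\mathbb C)$ as $(u_1,\dots,u_s)$, where $u_\ell=u|_{\Lambda_\ell}$. The point $y=\mathbf e(u|_{R_\ell})$ depends only on $u_1,\dots,u_{\ell-1}$. The equations of block $\ell$ say that $u_\ell$ is a log root of $\operatorname{sp}_yf_{\beta_\ell}$.

Let $Y_\ell\subset T(R_\ell)$ be the set of values of $y$ on the solutions of the first $\ell-1$ blocks. It is finite for generic $f$, and it does not depend on $f_{\beta_\ell}$.

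Let $\mathcal R$ be the finite list of subgroups $M$, $R_\ell$ and $R_F$. Choose a nonempty Zariski open set $U\subset\mathbb C^A$, over which the roots form a covering, with the following properties.

1. For all $\ell$ and all $y\in Y_\ell$, the system $\operatorname{sp}_yf_{\beta_\ell}$ has $d_\ell$ simple roots, and no facing eliminant vanishes at it.
2. The conclusion of Lemma 3 holds for every $R\in\mathcal R$.
3. For $R\in\mathcal R$, two roots that agree on $R$ continue to do so along any path in $U$.

Property 1 holds generically because each $\operatorname{sp}_y$ is surjective. For property 3, agreement on $R$ is a Zariski closed condition on the covering by pairs of roots. On each component of that covering, it holds either identically or on a subset of smaller dimension. We remove from $U$ the closures of the images of these subsets.

Fix a base point $f\in U$.

### Step 1. Labelling the log roots

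For each $\ell$ and each $y\in Y_\ell$, choose logarithms $w_{\ell,1}(y),\dots,w_{\ell,d_\ell}(y)$ of the roots of $\operatorname{sp}_yf_{\beta_\ell}$. Define recursively
$$y_\ell(x)=\mathbf e\bigl(u(x)|_{R_\ell}\bigr),\qquad u(x)_\ell=\nu_\ell+w_{\ell,j_\ell}\bigl(y_\ell(x)\bigr).$$
Then $x\mapsto u(x)$ is a bijection from $X$ to the set of log roots.

**Claim.** *Let $R\in\mathcal R$. The roots $\mathbf e(u(x))$ and $\mathbf e(u(x'))$ agree on $R$ if and only if $x\sim_Rx'$. In that case $u(x)-u(x')=\nu(x)-\nu(x')$ on $R$.*

Put $\delta u=u(x)-u(x')$ and $\delta\nu=\nu(x)-\nu(x')$. For a tight set $I$, consider two conditions:

- (a) $\delta u$ is integer-valued on $L_I$;
- (b) $\delta\nu$ is integer-valued on $L_I$, and $j_\ell=j'_\ell$ for all $\beta_\ell\subset I$.

We show by induction on $|I|$ that they are equivalent, and that they imply $\delta u=\delta\nu$ on $\mathbb QL_I$. This is trivial for $I=\emptyset$.

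Let $\beta_\ell$ be the last block in $I$, and put $I'=I\cap I_{\ell-1}$. Then $R_\ell\subset L_I\cap\mathbb QL_{I'}$. Either condition for $I$ implies the same condition for $I'$, and hence $\delta u=\delta\nu$ on $\mathbb QL_{I'}$. Either condition then makes this common function integer-valued on $R_\ell$. Therefore $y_\ell(x)=y_\ell(x')=:y$, and
$$\delta u|_{\Lambda_\ell}=\nu_\ell-\nu'_\ell+w_{\ell,j_\ell}(y)-w_{\ell,j'_\ell}(y).$$
This is integer-valued exactly when $j_\ell=j'_\ell$. So either condition gives $j_\ell=j'_\ell$ and $\delta u=\delta\nu$ on $\mathbb QL_I$, and hence the other condition. This completes the induction.

Now take $I=I(R)$. By property 2, the function $\delta u$ is integer-valued on $R$ if and only if it is integer-valued on $R+L_I$. Since $R\subset\mathbb QL_I$, the Claim follows.

The case $R=M$ is the assertion of the theorem about $\sim_M$.

### Step 2. Normalizing the labels

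We adjust the logarithms $w_{\ell,j}$ successively for $\ell=1,\dots,s$. The adjustment at level $\ell$ does not change the earlier components of $u(x)$. The Claim holds for any choice of logarithms.

For each facing $F$ of $B^{(\ell)}$ and each $y\in Y_\ell$, choose a logarithm $p_F(y)$ of the nonzero number $y^{-\chi_F}P_{F,y}(f_{\beta_\ell})$. By Lemma 5(2), we can choose it to depend only on $y|_{R_F}$.

We want the following identity for all $x$, where $y=y_\ell(x)$:
$$\sum_jw_{\ell,j}(y)-\sum_F\bigl(p_F(y)+\langle u(x),\chi_F\rangle\bigr)v_F=\epsilon-\sum_F\lfloor\langle\nu(x),\chi_F\rangle\rfloor\,v_F. \tag{6}$$
By (P), the two sides differ by an element of $\Lambda_\ell^\vee$. By the Claim for $R_\ell$, the number $\langle u(x),\chi_F\rangle-\lfloor\langle\nu(x),\chi_F\rangle\rfloor$ depends only on $y$. So the difference of the two sides depends only on $y$. We absorb it into $w_{\ell,1}(y)$, and then (6) holds.

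### Step 3. Every monodromy transformation is admissible

Let $f^\tau$, $\tau\in[0,1]$, be a loop in $U$ based at $f$, with monodromy $\gamma$. Let $u^\tau(x)$ be the continuation of $u(x)$, so that $u^1(x)=u(\gamma x)$.

Fix $\ell$. Put $y=y_\ell(x)$ and $y^\tau=\mathbf e(u^\tau(x)|_{R_\ell})$. By property 3, the path $y^\tau$ depends only on $y$, and its restriction to $R_F$ depends only on $y|_{R_F}$.

By property 1, each $w_{\ell,j}(y)$ continues to a log root $w^\tau_j(y)$ of $\operatorname{sp}_{y^\tau}f^\tau_{\beta_\ell}$. By uniqueness of continuation, $u^\tau(x)_\ell=\nu_\ell+w_{j_\ell}^\tau(y)$. At the endpoint,
$$w_j^1(y)=t_j(y)+w_{\ell,\sigma(y)(j)}(y^1)$$
for some $t_j(y)\in\Lambda_\ell^\vee$ and $\sigma(y)\in S_{d_\ell}$. By the Claim, this is (2), with data constant on $\sim_{R_\ell}$-classes.

Likewise, continue $p_F(y)$ to a logarithm $p_F^\tau(y)$ of $(y^\tau)^{-\chi_F}P_{F,y^\tau}(f^\tau_{\beta_\ell})$. Then
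$$p_F^1(y)=p_F(y^1)+\mu_F(y)$$
for an integer $\mu_F(y)$ that depends only on $y|_{R_F}$. By the Claim, $\mu_F$ is constant on $\sim_{R_F}$-classes.

By (P), the continuous function
$$\Phi(\tau)=\sum_jw_j^\tau(y)-\sum_F\bigl(p_F^\tau(y)+\langle u^\tau(x),\chi_F\rangle\bigr)v_F$$
takes values in the discrete set $\epsilon+\Lambda_\ell^\vee$. It is therefore constant. Applying (6) at $x$ and at $\gamma x$ gives
$$\Phi(0)=\epsilon-\sum_F\lfloor\langle\nu(x),\chi_F\rangle\rfloor v_F,$$
$$\Phi(1)=\epsilon+\sum_jt_j(y)-\sum_F\bigl(\mu_F(y)+\lfloor\langle\nu(\gamma x),\chi_F\rangle\rfloor\bigr)v_F.$$
The equality $\Phi(0)=\Phi(1)$ is (3). Thus $\operatorname{Mon}(A)\subset\Gamma$.

### Step 4. Every admissible map is a monodromy transformation

Let $\gamma\in\Gamma$. We show by induction on $\ell$ that some element of $\operatorname{Mon}(A)$ has the same first $\ell$ components as $\gamma$. The case $\ell=0$ is trivial.

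Suppose that $\eta\in\operatorname{Mon}(A)$ has the same first $\ell-1$ components as $\gamma$. By Step 3, $\eta$ is admissible. Let $(t,\sigma,\mu_F)$ and $(t',\sigma',\mu'_F)$ be the data of $\gamma$ and $\eta$ at level $\ell$. By the Claim, we may regard them as functions on $Y_\ell$. Put
$$\theta(y)=(t'(y);\sigma'(y))^{-1}\,(t(y);\sigma(y))\in\Lambda_\ell^\vee\wr S_{d_\ell}.$$
The floor terms in (3) are the same for $\gamma$ and $\eta$. So the sum of $\theta(y)$ is $\sum_F(\mu_F-\mu'_F)(y)\,v_F$, and $\theta$ satisfies (5).

Vary $f_{\beta_\ell}$ and keep all other equations fixed. The systems that remain in $U$ form a nonempty Zariski open set $V\subset\mathbb C^{A_{\beta_\ell}}$. By property 1, Proposition 6 applies to $V$ and $Y_\ell$. It gives a loop whose monodromy $\eta'\in\operatorname{Mon}(A)$ fixes the first $\ell-1$ components of every $x$, and acts on the $\ell$-th component by $\theta(y_\ell(x))$.

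Then $\eta\eta'$ has the same first $\ell$ components as $\gamma$. For $\ell=s$ we obtain $\gamma\in\operatorname{Mon}(A)$. This proves Theorem 1. ∎

## 7. Consequences and examples

### 7.1. A quantitative Abel–Ruffini theorem

Let $\kappa_\ell=|Y_\ell|$ be the number of $\sim_{R_\ell}$-classes. With $I=I(R_\ell)$, it equals
$$\kappa_\ell=\Bigl[R_\ell+L_I:\bigoplus_{\beta_q\subset I}\Lambda_q\Bigr]\prod_{\beta_q\subset I}d_q.$$
Let $\mathcal E_\ell$ be the lattice of families $(t_j(y))_{j\in[d_\ell],\,y\in Y_\ell}$ satisfying (5).

Let $\mathcal K$ be the kernel of $\Gamma\to G_A$. It consists of the admissible maps for which all $\sigma_\ell$ are trivial and $t(x)=\nu(\gamma x)-\nu(x)$ lies in $M^\vee$ for every $x$. For these maps the difference of floors in (3) equals $\langle t(x),\chi_F\rangle$. So $\mathcal K$ is a lattice of $M^\vee$-valued functions on the finite set $X/{\sim_M}$, defined by explicit linear conditions over $\mathbb Z$.

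Let $\mathcal K_\ell\subset\mathcal E_\ell$ consist of the level-$\ell$ data of those elements of $\mathcal K$ that fix the first $\ell-1$ components.

**Corollary 7.** *The group $G_A$ has a normal series with quotients $(\mathcal E_\ell/\mathcal K_\ell)\rtimes(S_{d_\ell})^{\kappa_\ell}$, for $\ell=1,\dots,s$. Hence*
$$|G_A|=\prod_\ell(d_\ell!)^{\kappa_\ell}\,[\mathcal E_\ell:\mathcal K_\ell].$$
*Its nonabelian composition factors are $\kappa_\ell$ copies of the alternating group of degree $d_\ell$, for each $\ell$ with $d_\ell\ge5$.*

*Proof.* Let $\Gamma_\ell$ be the normal subgroup of $\Gamma$ that fixes the first $\ell-1$ components. For its elements, the floor terms at level $\ell$ cancel. Together with Step 4, this gives
$$\Gamma_\ell/\Gamma_{\ell+1}=\mathcal E_\ell\rtimes(S_{d_\ell})^{\kappa_\ell}.$$
The image of $\mathcal K\cap\Gamma_\ell$ in this quotient is $\mathcal K_\ell$. The images of the $\Gamma_\ell$ in $G_A=\Gamma/\mathcal K$ form the required series. ∎

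In particular, the system is solvable by radicals exactly when all $d_\ell\le4$. This recovers the criteria of [EG] and [E].

### 7.2. Which groups occur when $K$ is cyclic

For $p\mid m$, the complex reflection group $G(m,p,d)$ is the subgroup of $(\mathbb Z/m)\wr S_d$ in which the sum of the $d$ entries is divisible by $p$.

**Corollary 8.** *The Galois groups of irreducible tuples with cyclic $K$ are exactly the groups $G(m,p,d)$ with $p\mid\gcd(m,d)$, where $p=1$ if $d=2$.*

*Proof.* By Corollary 2, the group is $G(m,p,d)$ with $m=|K|$ and $p=[K:H]$.

Translate a generic system along a loop of class $\nu\in L^\vee$ in $T(L)$. The resulting monodromy is $(\nu,\dots,\nu;1)$. Hence $dK\subset H$, that is, $p\mid d$. If $d=2$, Lemma 4 gives $(\nu,0;1)\in\Gamma$ for every $\nu$, so $p=1$.

Conversely, the cases with $d\le2$ are realized by the univariate support $\{0,m,\dots,dm\}$.

Let $d\ge3$ and $n=d-1$. Take every $A_i$ equal to
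$$\{0,e_1,\dots,e_n,-e_1-\dots-e_n\}\subset L=\mathbb Z^n.$$
The mixed volume is $d$. By (1), the nonzero $v_F$ are the inner facet normals $-\mathbf 1$ and $-\mathbf 1+de_i^\vee$, where $\mathbf 1=\sum_i e_i^\vee$.

Define $\varphi:L^\vee\to\mathbb Z/m$ by $\varphi(e_1^\vee)=1$, $\varphi(e_2^\vee)=p-1$, and $\varphi(e_i^\vee)=0$ for $i>2$. Regard $A$ as a tuple in $M=(\ker\varphi)^\vee\supset L$. Then $K=\mathbb Z/m$, and $H$ is generated by $p$ and $d$, hence by $p$. ∎

### 7.3. Two trinomials

A pair of three-point supports in $M=\mathbb Z^2$ is irreducible exactly when both are nondegenerate triangles. For such a pair, orient the six edges counterclockwise. Discard any two edges of one triangle whose inner normals lie in the open normal cone of the same vertex of the other triangle. Let $L^\circ$ be the lattice generated by the remaining edge vectors, and put $q=[M:L]$.

**Corollary 9.** *In this setting $K/H\cong L/(L^\circ+qM)$. Thus $G_A$ has index $[L:L^\circ+qM]$ in $K\wr S_d$.*

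*Proof.* Identify $L$ with $L^\vee$ by $a\mapsto\det_L(a,\cdot)$. An edge vector becomes its lattice length times its primitive inner normal. Since $\det_M=q\det_L$, the lattice $qM$ becomes $M^\vee$.

There are two kinds of facings.

- If $F$ is a vertex of one triangle, then $v_F$ is the sum of the edges of the other triangle whose normals lie in the open normal cone of that vertex.
- If $F$ is a pair of edges with the same inner normal, then $v_F$ generates the lattice spanned by these two edges.

An open normal cone cannot contain all three normals of a triangle. So if two edges are discarded, the third is retained, and their sum is minus the third. Hence the $v_F$ generate $L^\circ$. Now apply Corollary 2. ∎

**Example.** For $m\ge3$, consider
$$a+bx^m+cxy=a'+b'y^m+c'xy=0.$$
Here $K=\mathbb Z/m$ and $d=q=m$. The four edges at $(1,1)$ are discarded, so $L^\circ=m\mathbb Z^2$ and $H=0$. The Galois group is $G(m,m,m)$, which has index $m$ in the wreath product.

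### 7.4. A reducible system in three variables

Let $f_1(y_1)$ and $f_2(y_2)$ be general polynomials of degrees $p$ and $q$, and let
$$f_3=(a+by_1)+cz^m+(a'+b'y_2)z^{2m}.$$
The third block has $R_3=\mathbb Z^2$ and $d_3=2$. Its two facings have $v_F=\pm1$ and $\chi_F=0$. Their lattices $R_F$ are the two coordinate axes of $R_3$.

By Theorem 1, $G_A$ is the subgroup of
$$\bigl((\mathbb Z/m)\wr S_2\bigr)^{[p]\times[q]}\rtimes(S_p\times S_q)$$
in which the sum at position $(i,j)$ has the form $\mu(i)-\mu'(j)$, for some functions $\mu$ and $\mu'$. Its order is $p!\,q!\,(2m)^{pq}\,m^{p+q-1}$.
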